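\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ran}{Ran}
\newcommand{\R}{\mathbb{R}}
\newcommand{\lb}{\overline{\lambda}}

\begin{document}
\title{A Weyl Law and Floquet Expansions on Time-Periodic Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
Linear reaction-diffusion equations are considered on smooth, periodically moving domains in $\R^N$, $N\geq2$, with zero Dirichlet conditions. For almost every motion of the domain, we prove that there are infinitely many Floquet exponents and that they obey a Weyl law: the real part of the $k$th exponent is asymptotic to the time average of the $k$th eigenvalue of the frozen domains, with a power-saving remainder. For the same motions, the Floquet solutions are complete, and every solution has a Floquet expansion which converges at all positive times. Any motion acquires these properties after an arbitrarily small perturbation near one boundary point. An example shows that, without such a perturbation, the Weyl law can fail by an arbitrarily large factor.

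\section{Introduction}
Let $\Omega(t)\subset\R^N$, $N\geq 2$, be a smooth, bounded, connected domain which moves smoothly with period $T$. We are concerned with solutions, of either sign, to
\begin{equation}\label{eq_psi}
\frac{\partial\psi}{\partial t}=\nabla\cdot(D\nabla\psi)+\beta\cdot\nabla\psi-V\psi \quad\textrm{in }\Omega(t),\qquad \psi=0\quad\textrm{on }\partial\Omega(t).
\end{equation}
The main case is $\psi_t=D\nabla^2\psi+f'(0)\psi$ with constant coefficients, which is the linearisation at zero of a population model in a seasonally changing habitat. More generally, $D$, $\beta$ and $V$ may be real $T$-periodic functions of $(x,t)$, with $D$ a symmetric and uniformly positive definite matrix. We assume that they extend to a strip $|\operatorname{Im}x|<r_0$ as smooth functions which are holomorphic in $x$ and bounded together with each derivative.

When the domain and coefficients are constant in time and $\beta=0$, two classical facts describe all solutions. Every solution is a series of modes $e^{-\lambda_kt}\phi_k(x)$, and the rates $\lambda_k$ obey Weyl's law. On a periodic domain the natural modes are the Floquet solutions $e^{-\mu_kt}\phi_k(x,t)$, with $\phi_k$ periodic in $t$. Our aim is to prove both facts for these modes.

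The first exponent $\mu_1$ is the principal periodic eigenvalue of Castro and Lazer \cite{CasLaz}; see also Hess \cite{Hess}. Its dependence on a moving domain was studied by Allwright \cite{All}, whose paper is our starting point. Let $\lambda_k(t)$ be the $k$th Dirichlet eigenvalue of $-\nabla\cdot(D\nabla)+V+\frac12\nabla\cdot\beta$ on $\Omega(t)$, and put
\begin{equation}
\lb_k=\frac1T\int_0^T\lambda_k(t)\,dt .
\end{equation}
For the heat equation, it is shown in \cite{All} that $\mu_1\geq\lb_1$ and that $\mu_1\to\lb_1$ as the frequency tends to zero. It is also shown there, by a method of Liu, Lou, Peng and Zhou \cite{LLPZ}, that $\mu_1$ increases with the frequency.

Much less is known beyond $\mu_1$. The period map is compact but in general not normal, so abstract theory does not provide even a second exponent. In one space dimension, where nodal arguments and large spectral gaps are available, a full Floquet theory was developed by Chow, Lu and Mallet-Paret \cite{CLM1,CLM2}. In higher dimensions, the existence and completeness of Floquet solutions form a long-standing problem, described by Kuchment in \cite[Chapter 5]{Kuc1} and \cite[Section 9]{Kuc2}. The positive results reported there place severe restrictions on the periodic terms, and there are abstract parabolic equations with no Floquet solutions at all. A moving domain has the further difficulty that, after a change of variables, the principal part of the operator depends on time.

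In Section \ref{sec_setup} we transform the problem onto a fixed domain and define `almost every motion', in the sense of prevalence \cite{HSY}. Section \ref{sec_bounds} contains bounds which hold for every motion, and Section \ref{sec_boundary} contains the main estimates. In Section \ref{sec_weyl} (Theorem \ref{thm_weyl}) we prove that, for almost every motion,
\begin{equation}\label{eq_intro}
\re\mu_k=\lb_k+O\big(\lb_k^{\,3/4}(\log\lb_k)^{1/2}\big)\qquad\textrm{as }k\to\infty .
\end{equation}
No smallness of the frequency or amplitude is required. For the heat equation this gives
\begin{equation}
\re\mu_k\sim 4\pi^2D\left(\frac{k}{|B_1|}\right)^{2/N}\frac1T\int_0^T\frac{dt}{|\Omega(t)|^{2/N}},
\end{equation}
where $B_1$ is the unit ball. Thus the averaging formula which describes $\mu_1$ for slow motions describes the high exponents at any fixed frequency. In Section \ref{sec_expansion} (Theorem \ref{thm_expansion}) we prove, for the same motions, that the generalised Floquet solutions are complete and that the Floquet expansion of every solution converges for all $t>0$. The restriction to almost every motion cannot be removed from \eqref{eq_intro}: see Example \ref{ex_shell}.

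The proof compares two estimates for the derivative of the evolution with respect to the boundary. Unique continuation shows that some small displacement of the boundary couples any forward solution to any backward solution, with a loss of at most $\Lambda^{C\sqrt\Lambda}$ when both have decay rate at most $\Lambda$. Complex analysis shows that, for almost every motion, the logarithmic derivative of the resolvent is at most a power of $\Lambda$. Together these bound the resolvent, and they force each individual singular value of the evolution to be almost multiplicative in time.

The principle that a small random perturbation can produce a Weyl law for a non-self-adjoint operator is known from the work of Hager, Sj\"ostrand and Bordeaux Montrieux \cite{HS,BMS}. Their results concern elliptic problems with random operator or potential perturbations, and do not apply to \eqref{eq_psi}.

\section{Floquet exponents $\mu_k$}\label{sec_setup}
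Fix a smooth, bounded, connected domain $\Omega_0$ and let $\mathcal X=C^\infty(\overline{\Omega_0}\times\R/T\mathbb Z;\R^N)$. A \emph{motion} is a map $\Phi\in\mathcal X$ such that each $\Phi(\cdot,t)$ is an embedding with $J=\det\nabla\Phi>0$. The motions form an open set $\mathcal M\subset\mathcal X$, and we write $\Omega(t)=\Phi(\Omega_0,t)$. Adding a constant to $V$ shifts $\mu_k$ and $\lambda_k$ equally, so we assume that $V+\frac12\nabla\cdot\beta\geq0$.

The substitution $u(\xi,t)=J^{1/2}\psi(\Phi(\xi,t),t)$ is unitary from $L^2(\Omega(t))$ to $L^2(\Omega_0)$. It turns \eqref{eq_psi} into
\begin{equation}\label{eq_u}
u_t=\mathcal Lu:=-A(t)u+S(t)u\quad\textrm{in }\Omega_0,\qquad u=0\quad\textrm{on }\partial\Omega_0,
\end{equation}
where $A=-\nabla\cdot(G\nabla)+W$, $S=X\cdot\nabla+\frac12\nabla\cdot X$, and
\begin{equation}\label{eq_coeff}
\begin{gathered}
G=(\nabla\Phi)^{-1}(D\circ\Phi)(\nabla\Phi)^{-\top},\qquad X=(\nabla\Phi)^{-1}(\Phi_t+\beta\circ\Phi),\\
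W=(V+\tfrac12\nabla\cdot\beta)\circ\Phi+J^{-1/2}\nabla\cdot(G\nabla J^{1/2}).
\end{gathered}
\end{equation}
We work in the complex space $L^2(\Omega_0)$, with norm $\|\cdot\|$. The operator $S(t)$ is skew-symmetric on $H^1_0$, and $A(t)$ is self-adjoint with eigenvalues $\lambda_k(t)\asymp k^{2/N}$. Its quadratic form $\mathfrak a_t$ satisfies
\begin{equation}\label{eq_form}
\mathfrak a_t(f)\asymp\|f\|_{H^1}^2,\qquad |\partial_t\mathfrak a_t(f)|+\|S(t)f\|^2\leq C\mathfrak a_t(f).
\end{equation}
In particular, $\lambda_k(t)\leq e^{C|t-s|}\lambda_k(s)$. Positive constants $c$, $C$ may change from line to line and may depend on the motion.

Let $U(b,a)$ be the evolution operator of \eqref{eq_u}; it is a compact contraction. We call $u(t)=U(t,a)f$ a \emph{forward} solution and $v(t)=U(b,t)^*g$ a \emph{backward} solution. Since $v(-t)$ solves an equation of the form \eqref{eq_u}, each estimate for forward solutions has a backward counterpart.

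List the non-zero eigenvalues of $M=U(T,0)$, with algebraic multiplicity, as
\begin{equation}
\rho_k=e^{-T\mu_k},\qquad |\rho_1|\geq|\rho_2|\geq\cdots .
\end{equation}
If the list ends, we continue it by $\rho_k=0$, $\re\mu_k=+\infty$. The solution starting from a generalised eigenvector for $\rho_k\neq 0$ has the form $e^{-\mu_kt}\sum_{i=0}^p t^i\phi_i(\xi,t)$ with $T$-periodic $\phi_i$. It is called a \emph{generalised Floquet solution}.

We next describe the perturbations. Fix $\xi_0\in\partial\Omega_0$, an integer $m_0\geq2$, and $\chi\in C_c^\infty((-2,2)^{N+1})$ with $\chi\geq0$ and $\chi=1$ on $[-1,1]^{N+1}$. Let $Y_1,Y_2,\dots$ be the $T$-periodic extensions of the vector fields
\begin{equation}\label{eq_bumps}
2^{-m^2}\chi(2^m\xi-p,\ 2^mt/T-l)\,e_i,
\end{equation}
listed in order of increasing $m$. Here $m\geq m_0$, $0\leq l<2^m$ and $1\leq i\leq N$ are integers, and $p\in\mathbb Z^N$ satisfies $|2^{-m}p-\xi_0|\leq2^{-m_0}$. For independent $\theta_j$, uniformly distributed on $[-1,1]$, set
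\begin{equation}
\Phi_\theta=\Phi+\sum_j\theta_jY_j .
\end{equation}
There are at most $C2^{m(N+1)}$ fields with a given $m$, so the series converges in $\mathcal X$, uniformly in $\theta$. For large $m_0$, its sum is as small as we please in $\mathcal X$ and is supported as near to $\xi_0$ as we please.

A property holds for \emph{almost every motion} if the exceptions lie in a Borel set $\mathcal N\subset\mathcal M$ such that $\mathbb P(\Phi_\theta\in\mathcal N)=0$ for \emph{every} $\Phi\in\mathcal X$. Such a property is prevalent in the sense of \cite{HSY}, and in particular holds on a dense subset of $\mathcal M$. Our results are valid for every choice of $\xi_0$ and $m_0$. For a quantity $F$ which depends on the motion, we write $\partial_jF=\frac{d}{d\zeta}F(\Phi+\zeta Y_j)|_{\zeta=0}$.

\section{Bounds on $\mu_k$ and an example}\label{sec_bounds}
From now on $0\leq a<b\leq T$ and $\ell=b-a$, and $s_k(\cdot)$ denotes the $k$th singular value. For the heat equation, the case $k=1$ of the following bound is \cite[Theorem 1]{All}.

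\begin{theorem}\label{thm_sums}
For every motion and every $k$, $\ \sum_{i\leq k}\re\mu_i\geq\sum_{i\leq k}\lb_i$.
\end{theorem}
\begin{proof}
Let $\Gamma(t)$ be the Gram determinant of $k$ forward solutions which are orthonormal at time $a$. If $\Gamma$ vanishes, it remains zero afterwards. While $\Gamma>0$, let $f_1,\dots,f_k$ be an orthonormal basis for the span of the solutions at time $t$. Ky Fan's principle gives
\[
\frac{\Gamma'}{2\Gamma}=\re\sum_{i\leq k}\langle\mathcal Lf_i,f_i\rangle\leq-\sum_{i\leq k}\lambda_i(t).
\]
Hence $\prod_{i\leq k}s_i(U(b,a))\leq\exp(-\int_a^b\sum_{i\leq k}\lambda_i)$. Now use Weyl's inequality $\prod_{i\leq k}|\rho_i|\leq\prod_{i\leq k}s_i(M)$.
\end{proof}

\begin{example}\label{ex_shell}
Consider $\psi_t=\nabla^2\psi$ on $\Omega(t)=\{r_1(t)<|x|<r_2(t)\}$, where $r_2^N=r_1^N+1$. Given $H\geq1$, let $r_1\geq1$ be smooth and periodic, equal to $1$ for a third of the period and to $H$ for another third. The volume is always $|B_1|$, so $\lim k^{-2/N}\lb_k$ does not depend on $H$.

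The evolution splits as an orthogonal sum over a basis of spherical harmonics. For a harmonic of degree $l$, the frozen operator is equivalent to
\[
-\partial_r^2+r^{-2}\big(l(l+N-2)+\tfrac14(N-1)(N-3)\big)\quad\textrm{on }(r_1,r_2).
\]
Since $r_2-r_1\leq1/r_1\leq 1$, its $m$th eigenvalue is at least $r_1^2m^2+l^2/r_2^2$. The time average of this is at least $H^2m^2/3+l^2/12$. The proof of Theorem \ref{thm_sums} applies within each summand, so the $m$th exponent there has real part at least $(H^2m^2+l^2)/12$. There are at most $C_N(1+l)^{N-1}$ harmonics of degree at most $l$. Hence at most $C_N\Lambda^{N/2}/H$ exponents have real part at most $\Lambda$, and
\begin{equation}
\liminf_{k\to\infty}\ \re\mu_k/\lb_k\geq c_NH^{2/N}.
\end{equation}
So \eqref{eq_intro} fails for large $H$, in every dimension $N\geq2$.
\end{example}

The \emph{Dirichlet quotient} of a solution is $q(t)=\mathfrak a_t(u(t))/\|u(t)\|^2$. The next lemma is the classical logarithmic convexity argument; see \cite{BT}.

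\begin{lemma}\label{lem_q}
Let $u(t)=U(t,a)f$ with $f\neq0$. Then $u(t)\neq0$ on $[a,b]$, and
\begin{equation}\label{eq_q}
\frac{d}{dt}\log\|u\|=-q,\qquad q(t)\leq e^{C(t-s)}q(s)\qquad(a<s\leq t\leq b),
\end{equation}
where $s=a$ is allowed if $f\in H^1_0$. For $a<s\leq t\leq b$ we also have
\begin{gather}
q(t)\leq\frac{C}{s-a}\log\frac{\|u(a)\|}{\|u(s)\|},\label{eq_qbound}\\
\|u(t)\|\leq\|u(a)\|^{1-\gamma}\|u(b)\|^{\gamma},\qquad\gamma=c(t-a)/\ell\in(0,1).\label{eq_convex}
\end{gather}
\end{lemma}
\begin{proof}
While $u\neq0$, the first identity holds because $S$ is skew. Moreover, by \eqref{eq_form},
\[
q'\|u\|^2=(\partial_t\mathfrak a_t)(u)-2\|(A-q)u\|^2+2\re\langle Su,(A-q)u\rangle\leq Cq\|u\|^2 .
\]
This proves \eqref{eq_q} and shows that $\|u\|$ cannot reach zero. Integrating $q(t)\leq Cq(\tau)$ over $a<\tau<s$ gives \eqref{eq_qbound}. A linear change of variable gives $\int_a^bq\leq\frac{C\ell}{t-a}\int_a^tq$, which is \eqref{eq_convex}.
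\end{proof}
In particular $U(b,a)$ and its adjoint are injective, and so both have dense range.

\begin{lemma}\label{lem_short}
For every $k$, $\ e^{-C\ell}\int_a^b\lambda_k\,dt\leq-\log s_k(U(b,a))\leq e^{C\ell}\int_a^b\lambda_k\,dt$.
\end{lemma}
\begin{proof}
If $u(a)\neq 0$ lies in the span of the first $k$ eigenfunctions of $A(a)$, then $q(t)\leq e^{C\ell}\lambda_k(t)$ on $[a,b]$. On the other hand, any $k$-dimensional space of solutions contains one with $q(b)\geq\lambda_k(b)$, and then $q(t)\geq e^{-C\ell}\lambda_k(t)$ on $(a,b]$. The result follows from \eqref{eq_q} and the max-min formula for $s_k$.
\end{proof}

\section{Dependence of the evolution on the boundary}\label{sec_boundary}
\subsection{Unique continuation and the boundary flux}
Extend the coefficients of $\mathcal L$ smoothly to $\R^N\times\R$, with bounded derivatives and uniform ellipticity. We use two known results.

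The first is the doubling inequality of Escauriaza, Fern\'andez and Vessella \cite[Theorem 2]{EFV}. Let $G$ be symmetric, uniformly elliptic and Lipschitz, and suppose that $|y_t-\nabla\cdot(G\nabla y)|\leq C_0(|y|+|\nabla y|)$ in $B_4\times[-16,0]$. Then, for $0<r\leq\frac12$,
\[
\int_{B_{2r}}y(\cdot,0)^2\leq(C\Theta)^C\int_{B_r}y(\cdot,0)^2,\qquad \Theta=\int_{-16}^0\int_{B_4}y^2\Big/\int_{B_1}y(\cdot,0)^2 .
\]
We need the following consequence. There are $\varrho_0>0$ and $\kappa_0\in(0,\frac12)$ with this property. Let $\xi\in\overline{\Omega_0}$ and $\varrho\leq\varrho_0$, and let $y$ satisfy \eqref{eq_u} and $|y|\leq1$ in $B(\xi,\varrho)\times[t-\varrho^2,t]$, where balls are intersected with $\overline{\Omega_0}$. Then
\begin{equation}\label{eq_ts}
\sup_{B(\xi,r)}|y(\cdot,t)|\geq\Big(c\sup_{B(\xi,2\kappa_0\varrho)}|y(\cdot,t)|\Big)^{C\log(\varrho/r)}\qquad\textrm{for }0<r\leq\kappa_0\varrho .
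\end{equation}
The same holds for solutions of the extended equation in full cylinders, with any centre. In the interior, \eqref{eq_ts} follows by rescaling, taking real or imaginary parts, and iterating the doubling inequality, since the gradient estimate gives $\int_{B_1}y(\cdot,0)^2\geq c\sup_{B_{1/2}}|y(\cdot,0)|^{N+2}$. Near the boundary, use boundary normal coordinates for the metric $G(\cdot,t)^{-1}$. The mixed normal-tangential coefficients then vanish, so the odd reflection of $y$ satisfies an inequality with Lipschitz principal coefficients, to which the interior case applies.

The second result is null controllability, due to Fursikov and Imanuvilov \cite{FI}. Let $\mathcal O\subset\Omega_0$ be an open ball. For $0<\sigma\leq1$, $t\in\R$ and $f\in L^2(\Omega_0)$ there is a control $h$ such that the Dirichlet solution of
\begin{equation}\label{eq_control}
y_t=\mathcal Ly+1_{\mathcal O}h,\quad y(t-\sigma)=f,\qquad\textrm{has}\qquad y(t)=0,\quad \|h\|_{L^2(\mathcal O\times(t-\sigma,t))}\leq e^{C/\sigma}\|f\| .
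\end{equation}
For this form of the cost, with Lipschitz time-dependent principal coefficients and bounded lower-order terms, see the scalar case of \cite{GT}.

Write $\Sigma=\partial\Omega_0\times\R$, and let $\nu$ be the outward normal. Let $Z(z,r)$ be the closed ball about $z=(\xi,t)$ for the parabolic distance $\max(|\xi-\xi'|,|t-t'|^{1/2})$. We take $\varrho_0$ smaller than an exterior ball radius of $\Omega_0$.

\begin{lemma}\label{lem_cauchy}
There are $\kappa,\alpha\in(0,1)$ with the following property. Let $z\in\Sigma$, $r\leq\varrho_0$ and $0<\eta\leq H$. If a forward or backward solution satisfies $|u|\leq H$ in $Z(z,r)$ and $|\partial_\nu u|\leq\eta$ on $\Sigma\cap Z(z,r)$, then $|u|\leq C\eta^\alpha H^{1-\alpha}$ in $Z(z,\kappa r)$.
\end{lemma}
\begin{proof}
Take $u$ forward and extend it by zero outside $\Omega_0$. Then $(\partial_t-\mathcal L)u=(\nu\cdot G\nu)\,\partial_\nu u\,dS\,dt$. Let $u_1$ be the integral of the fundamental solution against the part of this measure in $Z(z,r)$. The Gaussian upper bound gives $|u_1|\leq C\eta\int_0^{2r^2}s^{-1/2}ds\leq C\eta$ in $Z(z,r)$. Inside $Z(z,r)$, the function $u-u_1$ solves the extended equation and is bounded by $CH$. With $\kappa=\kappa_0/2$, it is bounded by $C\eta$ on the exterior ball $B(\xi+\kappa r\nu,\kappa r)$. Apply \eqref{eq_ts} to this ball, with $\varrho=r/2$, at each time within $\kappa^2r^2$ of $t$.
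\end{proof}

In the next two lemmas $\Lambda$ is large, $I$ is a closed interval of length $2\Lambda^{-1/2}$, and $I'$ is its middle half. We suppose that $u$ is a forward or backward solution with
\begin{equation}\label{eq_slow}
q\leq\Lambda\ \textrm{ on }I,\qquad\max_I\|u\|=1 .
\end{equation}
Then $\|u\|\geq e^{-2\sqrt\Lambda}$ on $I$, and parabolic smoothing gives $|u|+|\nabla u|\leq\Lambda^C$ on $\overline{\Omega_0}\times I'$. The first lemma is a parabolic version of the Donnelly--Fefferman bound on the vanishing order of eigenfunctions \cite{DF}.

\begin{lemma}\label{lem_order}
If $t\in I'$, $\xi\in\partial\Omega_0$ and $0<r\leq1/\Lambda$, then $\sup_{B(\xi,r)}|u(\cdot,t)|\geq r^{C\sqrt\Lambda}$.
\end{lemma}
\begin{proof}
Take $u$ forward, and choose $\xi_*$ with $|u(\xi_*,t)|\geq e^{-C\sqrt\Lambda}$. Fix in advance two disjoint closed balls in $\Omega_0$. One of them does not contain $\xi_*$. Let $\mathcal O$ be the concentric open ball of half its radius, and let $\mathcal K$ be the connected set obtained by removing its interior from $\overline{\Omega_0}$.

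Let $y$ be given by \eqref{eq_control} with $\sigma=\frac12\Lambda^{-1/2}$ and $f=u(t-\sigma)$. Put $\tilde u=u-y$ on $[t-\sigma,t]$, and $\tilde u=0$ at earlier times. Then $\tilde u(t)=u(t)$, $\|\tilde u\|\leq e^{C\sqrt\Lambda}$, and $\tilde u$ satisfies \eqref{eq_u} outside $\overline{\mathcal O}$ at all times up to $t$. By local boundedness, $|\tilde u|\leq e^{C\sqrt\Lambda}$ within a fixed distance $\varrho\leq\varrho_0$ of $\mathcal K$.

Join $\xi_*$ to $\xi$ by a bounded number of points of $\mathcal K$, with steps of length at most $\kappa_0\varrho$. Applying \eqref{eq_ts} with radius $\kappa_0\varrho$ along this chain gives $\sup_{B(\xi,\kappa_0\varrho)}|u(\cdot,t)|\geq e^{-C\sqrt\Lambda}$. One more application, with radius $r$, completes the proof.
\end{proof}

\begin{lemma}\label{lem_flux}
There is $C_1\geq1$ such that the following holds. Let $z\in\Sigma$ and $r\leq1/\Lambda$, with $Z(z,r)\subset\R^N\times I'$. Then there is $z'\in\Sigma$ with $Z(z',r^{C_1})\subset Z(z,r)$ and
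\[
|\partial_\nu u(z')|\geq r^{C_1\sqrt\Lambda},\qquad|\partial_\nu u-\partial_\nu u(z')|\leq\tfrac1{10}|\partial_\nu u(z')|\quad\textrm{on }\Sigma\cap Z(z',r^{C_1}).
\]
\end{lemma}
\begin{proof}
By Lemmas \ref{lem_cauchy} and \ref{lem_order}, some $z_0\in\Sigma\cap Z(z,r/2)$ has $|\partial_\nu u(z_0)|\geq r^{C\sqrt\Lambda}$. Since $\sqrt\Lambda\leq r^{-1/2}$, for large $\Lambda$ we have
\begin{equation}\label{eq_ratio}
|u|+|\nabla u|\leq e^{1/r}|\partial_\nu u(z_0)|\qquad\textrm{in }Z(z,r).
\end{equation}
Put $h=r^2/4$. Starting from $z_0$, move to a point of $\Sigma$ within distance $h$ at which $|\partial_\nu u|$ is more than $e$ times larger, for as long as such a point exists. By \eqref{eq_ratio} there are at most $1/r$ moves. We therefore stop at a point $z'$ with $Z(z',h)\subset Z(z,r)$ and
\[
|\partial_\nu u|\leq\eta:=e|\partial_\nu u(z')|\qquad\textrm{on }\Sigma\cap Z(z',h).
\]
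Let $H_i=\max(\eta,\sup_{Z(z',\kappa^ih)}|u|)$. Then $\log(H_0/\eta)\leq1/r$, and Lemma \ref{lem_cauchy} gives
\[
\log(H_{i+1}/\eta)\leq C+(1-\alpha)\log(H_i/\eta).
\]
So $H_i\leq C\eta$ for some $i\leq C\log(1/r)$, and $h':=\kappa^ih\geq r^C$. By the boundary Schauder estimates, $\partial_\nu u$ is Lipschitz on $\Sigma\cap Z(z',h'/2)$ for the parabolic distance, with constant $C\eta/h'^2$. The conclusion follows for large $C_1$.
\end{proof}

\subsection{A lower bound for every motion}
\begin{theorem}\label{thm_coupling}
Let $\Lambda$ be large and let $I\subset(a,b)$ be a closed interval of length $2\Lambda^{-1/2}$. Suppose that $u(t)=U(t,a)f$ and $v(t)=U(b,t)^*g$ have Dirichlet quotients at most $\Lambda$ on $I$. Then, for some $j$,
\begin{equation}
|\langle\partial_jU(b,a)f,g\rangle|\geq j^2\Lambda^{-C\sqrt\Lambda}\max_I\|u\|\max_I\|v\| .
\end{equation}
\end{theorem}
\begin{proof}
We first derive a formula of Hadamard type, for a field $Y_j$ which vanishes near the times $a$ and $b$. Let $\psi$, $\varphi$ be the functions on $\Omega(t)$ which correspond to $u$, $v$, and let $\mathbf n$ be the outward normal to $\Omega(t)$. The derivative $\dot\psi$ of $\psi$ in the direction $Y_j$, at fixed $x$, satisfies the differential equation in \eqref{eq_psi}. It vanishes near time $a$, and equals $-(Y_j\cdot\mathbf n)\partial_{\mathbf n}\psi$ on the boundary. Since $\varphi$ solves the adjoint equation and vanishes on the boundary, Green's formula gives
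\[
\frac{d}{dt}\int_{\Omega(t)}\dot\psi\,\overline\varphi=\int_{\partial\Omega(t)}(Y_j\cdot\mathbf n)(\mathbf n\cdot D\mathbf n)\,\partial_{\mathbf n}\psi\,\overline{\partial_{\mathbf n}\varphi}.
\]
Integrating and returning to $\Omega_0$, we obtain
\begin{equation}\label{eq_hadamard}
\langle\partial_jU(b,a)f,g\rangle=\int_a^b\int_{\partial\Omega_0}(Y_j\cdot\mathbf p)\,\partial_\nu u\,\overline{\partial_\nu v}\,dS\,dt,
\end{equation}
where $\mathbf p$ is a smooth, nowhere vanishing field on $\Sigma$ which depends only on $\Phi$ and $D$.

Normalise $u$ and $v$ as in \eqref{eq_slow}, and let $t_0$ be the midpoint of $I$. Apply Lemma \ref{lem_flux} to $u$ in $Z((\xi_0,t_0),1/\Lambda)$, and then to $v$ in the resulting cylinder. This gives a cylinder $Z$, centred on $\Sigma$ and of radius $\Lambda^{-C_1^2}$. On $\Sigma\cap Z$, each of $\partial_\nu u$, $\partial_\nu v$ and a suitable component $\mathbf p_i$ is constant up to a relative error $\frac1{10}$. Hence $\mathbf p_i\,\partial_\nu u\,\overline{\partial_\nu v}$ equals a constant of modulus at least $\Lambda^{-C\sqrt\Lambda}$ there, up to a relative error $\frac12$.

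Choose $m$ with $2^{-m}\asymp\Lambda^{-3C_1^2}$. Let $Y_j$ be the field \eqref{eq_bumps}, with this $m$ and $i$, whose centre is nearest to that of $Z$. Its support lies in $Z$ modulo $T$, and $\chi=1$ on a subset of $\Sigma$ of measure at least $c2^{-mN}$. So \eqref{eq_hadamard} has modulus at least $c2^{-m^2-mN}\Lambda^{-C\sqrt\Lambda}$. Since $m\leq C\log\Lambda$ and $j\leq\Lambda^C$, the theorem follows.
\end{proof}

\subsection{An upper bound for almost every motion}
We shall use an elementary vector-valued relative of Nevanlinna's lemma on the logarithmic derivative.

\begin{lemma}\label{lem_logder}
Let $F$ be holomorphic in $|\zeta|<4$ with values in a Banach space, and suppose $\|F\|\leq e^E$, where $E\geq1$. For every $H\geq1$, the set of $x\in[-1,1]$ with $\|F'(x)\|>H(\|F(x)\|+e^{-E})$ has measure at most $CE^4/H$.
\end{lemma}
\begin{proof}
A Taylor polynomial $\Pi$ of order $d$, with $1\leq d\leq CE$, satisfies $\|F-\Pi\|+\|F'-\Pi'\|\leq e^{-E}$ on $[-1,1]$. Its coefficients span a space of dimension at most $d+1$. Using an Auerbach basis of that space, write $\Pi=\sum\Pi_if_i$ with $\|f_i\|=1$ and $|\Pi_i|\leq\|\Pi\|$. Suppose $x$ is at distance at least $h$ from the zeros of all the non-zero scalar polynomials $\Pi_i$. Then $\|\Pi'(x)\|\leq d(d+1)h^{-1}\|\Pi(x)\|$. The remaining $x$ have measure at most $2hd(d+1)$. We may assume $H\geq2$, and take $h=2d(d+1)/H$.
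\end{proof}

For an integer $n$, put $E=n^{N+1}$ and $L=n^{3N}$. Let $\mathcal I_n$ be the set of dyadic subintervals of $[0,T]$ of length $\ell\geq n^{-1/4}$. For $[a,b]\in\mathcal I_n$ and $U=U(b,a)$, define
\[
\mathcal R(w)=(1-wU)^{-1},\qquad F_0(w)=\det(1-wU),\qquad F_1(w)=F_0(w)\mathcal R(w).
\]
The Fredholm determinant $F_0$ and the first minor $F_1$ are entire functions of the trace class operator $wU$. Both are bounded by $\prod_k(1+|w|s_k(U))$; see \cite[Chapter V, Theorem 5.1]{GK}.

Replace $\Phi$ by $\Phi+\zeta Y_j$ in \eqref{eq_coeff}, with $\zeta$ complex. There is $\zeta_0>0$ such that, for $|\zeta|<\zeta_0$, the coefficients are holomorphic in $\zeta$ and $-\re\langle\mathcal Lf,f\rangle\geq c\|\nabla f\|^2$. The constants here are uniform in $j$, and in $\Phi$ on compact subsets of $\mathcal M$. By the variational theory of parabolic equations, $U$ is holomorphic in $\zeta$. The proof of Theorem \ref{thm_sums} applies with $\lambda_i(t)$ replaced by $ci^{2/N}$, and gives
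\begin{equation}\label{eq_decay}
s_k(U),\ |\rho_k(U)|\ \leq\ \exp(-c\ell k^{2/N}),
\end{equation}
where $\rho_k(U)$ are the eigenvalues of $U$. In particular $U$ is bounded, and therefore holomorphic, in the trace norm. If $n$ is large and $|w|\leq e^{n\ell+2}$, there is $k_0\leq Cn^{N/2}$ such that
\begin{equation}\label{eq_tail}
|w|e^{-c\ell k^{2/N}}\leq\tfrac12\quad(k>k_0),\qquad\sum_{k>k_0}|w|e^{-c\ell k^{2/N}}\leq Cn^{N/2}.
\end{equation}
It follows that
\begin{equation}\label{eq_Fbound}
|F_0|,\ \|F_1\|\leq\exp(Cn^{1+N/2})\leq e^E\qquad\textrm{for }|\zeta|<\zeta_0 .
\end{equation}

By a \emph{grid point} for $[a,b]$ we mean a number $w=e^{(p+2\pi ip')/L}$ with $p,p'\in\mathbb Z$ and $1\leq|w|\leq e^{n\ell+1}$. Call a motion \emph{regular} if, for all large $n$,
\begin{equation}\label{eq_regular}
\|\partial_jF_i(w)\|\leq j^2n^{20N}\big(\|F_i(w)\|+e^{-E}\big)
\end{equation}
holds for $i=0,1$, all $j$, all $[a,b]\in\mathcal I_n$ and all grid points $w$.

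\begin{theorem}\label{thm_regular}
Almost every motion is regular.
\end{theorem}
\begin{proof}
Both sides of \eqref{eq_regular} are continuous in the motion, so the regular motions form a Borel set. Fix $\Phi\in\mathcal X$. The set of $\theta$ with $\Phi_\theta\in\mathcal M$ is open in the compact metric space $[-1,1]^{\mathbb N}$, and so is a countable union of compact sets. Let $\mathcal K$ be one of these.

Consider one inequality \eqref{eq_regular}, and fix all the coordinates except $\theta_j$. The corresponding slice of $\mathcal K$ is covered by a bounded number of intervals of radius $\zeta_0/4$ with centres in the slice. By \eqref{eq_Fbound}, Lemma \ref{lem_logder} and Fubini's theorem, the part of $\mathcal K$ on which this inequality fails has probability at most $CE^4j^{-2}n^{-20N}$. There are at most $Cn^2L^2$ choices of interval and grid point. Summing over these and over $j$ gives at most $Cn^{6-10N}$, and the Borel--Cantelli lemma finishes the proof.
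\end{proof}

\subsection{The resolvent estimate}
\begin{theorem}\label{thm_resolvent}
Let $\Phi$ be regular. There is $C$ such that the following holds for large $n$, with $K_n=n^{C\sqrt n}$. For each $[a,b]\in\mathcal I_n$ and $x\in[0,n\ell]$ there is $R\in[e^x,e^{x+1}]$ such that $U=U(b,a)$ satisfies
\begin{gather}
\|(1-wU)^{-1}\|\leq K_n\qquad\textrm{for all }|w|=R,\label{eq_res}\\
R\,|\langle\partial_jUf,g\rangle|\leq j^2K_n\big(\|f\|+R\|Uf\|\big)\big(\|g\|+R\|U^*g\|\big)\qquad\textrm{for all }j,f,g.\label{eq_key}
\end{gather}
\end{theorem}
\begin{proof}
\emph{Step 1: choice of $R$.} Since $k_0\leq Cn^{N/2}$, we can choose $\log R\in L^{-1}\mathbb Z\cap[x,x+1]$ at distance at least $2n^{-N}$ from every number $-\log|\rho_k(U)|$ with $k\leq k_0$. On the annulus $|\log(|w|/R)|\leq n^{-N}$, each of the first $k_0$ factors of $F_0=\prod(1-w\rho_k(U))$ has modulus at least $n^{-N}/2$. By \eqref{eq_decay}, \eqref{eq_tail} and \eqref{eq_Fbound},
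\begin{equation}\label{eq_annulus}
|F_0|\geq\exp(-Cn^{N/2}\log n)\geq e^{-E},\qquad\|\mathcal R\|\leq e^{2E}
\end{equation}
on this annulus. Also $\|\mathcal R\|\geq1$, because $U$ is compact, and so $\|F_1\|\geq e^{-E}$. At a grid point $w$ with $|w|=R$, the quotient rule and \eqref{eq_regular} now give $\|\partial_j\mathcal R\|\leq4j^2n^{20N}\|\mathcal R\|$. Since $w\,\partial_jU=(1-wU)(\partial_j\mathcal R)(1-wU)$, we deduce that
\begin{equation}\label{eq_bilinear}
R\,|\langle\partial_jUf,g\rangle|\leq4j^2n^{20N}\|\mathcal R(w)\|\,\|(1-wU)f\|\,\|(1-wU)^*g\| .
\end{equation}

\emph{Step 2: the bound at a grid point.} Put $\varepsilon=1/\|\mathcal R(w)\|$. We claim that $\varepsilon\geq n^{-C\sqrt n}$, and may assume that $\varepsilon$ is below a small fixed constant. The operator $(1-wU)^*(1-wU)$ is a compact perturbation of the identity, so there are unit vectors $f$, $g$ with
\[
(1-wU)f=\varepsilon g,\qquad(1-wU)^*g=\varepsilon f .
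\]
Let $u(t)=U(t,a)f$ and $v(t)=U(b,t)^*g$. Then $\|u(b)\|$ and $\|v(a)\|$ are at least $1/(2R)\geq e^{-Cn\ell}$. Since $\|v\|$ is non-decreasing, the backward form of \eqref{eq_qbound} shows that $v$ has quotient at most $Cn$ on the first half of $[a,b]$.

By \eqref{eq_qbound} and \eqref{eq_form}, the vector $f_1=wu(b)=f-\varepsilon g$ satisfies $\mathfrak a_a(f_1)\leq Cn\|f_1\|^2$. Lemma \ref{lem_q} gives $\|U(a+1/n,a)f_1\|\geq2c$, and so $\|u(a+1/n)\|\geq2c-\varepsilon\geq c$. By \eqref{eq_qbound} again, $u$ has quotient at most $Cn$ on $[a+1/n,b]$.

Apply Theorem \ref{thm_coupling} with $\Lambda=Cn$, on the interval $I$ which begins at $a+1/n$. Here $\max_I\|u\|\geq c$ and $\max_I\|v\|\geq1/(2R)$. Together with \eqref{eq_bilinear}, this gives, for some $j$,
\[
j^2n^{-C\sqrt n}\leq R\,|\langle\partial_jUf,g\rangle|\leq4j^2n^{20N}\varepsilon .
\]
The claim follows. Using it in \eqref{eq_bilinear} at the grid point $w=R$ proves \eqref{eq_key}.

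\emph{Step 3: the whole circle.} Write $\mathcal R(Re^{i\vartheta})=\sum_{l\in\mathbb Z}\mathcal R_le^{il\vartheta}$. By \eqref{eq_annulus}, $\|\mathcal R_l\|\leq\exp(2E-|l|n^{-N})$, so that $\sum_{|l|\geq L/2}\|\mathcal R_l\|\leq1$ for large $n$. Discrete Fourier inversion at the $L$ grid points of the circle then gives $\|\mathcal R_l\|\leq n^{C\sqrt n}+1$ for $|l|<L/2$. Summing over $l$ proves \eqref{eq_res}.
\end{proof}

\section{Asymptotic behaviour of $\mu_k$ as $k\to\infty$}\label{sec_weyl}
Let $\Phi$ be regular and let $k$ be large. By Lemma \ref{lem_short} we can take $n=\lceil C_2\lb_k\rceil$, with $C_2$ independent of $k$, so that
\begin{equation}\label{eq_n}
cn\ell\leq-\log s_k(U(b,a))\leq n\ell/2\qquad\textrm{for all }0\leq a<b\leq T .
\end{equation}

\begin{lemma}\label{lem_mult}
Let $[a,b]\in\mathcal I_n$ have midpoint $t$, and put $U=U(b,a)$, $U_1=U(t,a)$, $U_2=U(b,t)$. Then
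\[
|\log s_k(U)-\log s_k(U_1)-\log s_k(U_2)|\leq C\sqrt n\log n .
\]
\end{lemma}
\begin{proof}
Write $s=s_k(U)$. Let $f$, $g$ be unit vectors with $\|U_1f\|,\|U_2^*g\|\geq e^{-n\ell}$. By \eqref{eq_qbound}, the corresponding forward and backward solutions have quotients at most $Cn$ on the middle half of $[a,b]$. Apply Theorem \ref{thm_coupling} on an interval centred at $t$, and then \eqref{eq_key} with $x=-\log s$. This gives
\begin{equation}\label{eq_star}
\|U_1f\|\,\|U_2^*g\|\leq n^{C\sqrt n}\,s\left(1+\frac{\|Uf\|}{s}\right)\left(1+\frac{\|U^*g\|}{s}\right).
\end{equation}
We make two choices of $f$ and $g$. Both are admissible by \eqref{eq_n}, since $U_1$ and $U_2$ are contractions.

First, $\|Uf\|\leq s\|f\|$ on a subspace of codimension $k-1$. That subspace contains a unit vector $f$ with $\|U_1f\|\geq s_k(U_1)$. Likewise, there is a unit vector $g$ with $\|U^*g\|\leq s$ and $\|U_2^*g\|\geq s_k(U_2)$. Then \eqref{eq_star} gives $s_k(U_1)s_k(U_2)\leq4n^{C\sqrt n}s$.

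Second, $\|Uf\|\geq s\|f\|$ on a subspace of dimension $k$. That subspace contains a unit vector $f$ for which $U_1f$ is orthogonal to the first $k-1$ right singular vectors of $U_2$. Thus $s\leq\|Uf\|\leq s_k(U_2)\|U_1f\|$. Likewise, there is a unit vector $g$ with $s\leq\|U^*g\|\leq s_k(U_1)\|U_2^*g\|$. The right side of \eqref{eq_star} is now at most
\[
4n^{C\sqrt n}s^{-1}s_k(U_1)s_k(U_2)\,\|U_1f\|\,\|U_2^*g\|,
\]
and so $s\leq4n^{C\sqrt n}s_k(U_1)s_k(U_2)$.
\end{proof}

\begin{lemma}\label{lem_eig}
We have $(2eK_n)^{-1}s_k(M)\leq|\rho_k|\leq2eK_n\,s_k(M)$.
\end{lemma}
\begin{proof}
Given $x\in[0,nT]$, take $R$ from Theorem \ref{thm_resolvent} for the interval $[0,T]$. Let $P$ be the Riesz projection of $M$ for the eigenvalues with $|\rho|>1/R$, and let $M_P$ be the restriction of $M$ to $\Ran P$. On $|w|=R$,
\[
(1-wM)^{-1}=\sum_{l\geq0}w^lM^l(1-P)-\sum_{l\geq1}w^{-l}M_P^{-l}P .
\]
Cauchy's estimates and \eqref{eq_res} therefore give
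\begin{equation}\label{eq_proj}
\|1-P\|\leq K_n,\qquad\|M(1-P)\|\leq K_n/R,\qquad\|M_P^{-1}P\|\leq K_nR .
\end{equation}
Write $s=s_k(M)$. If $|\rho_k|\leq1/R$, then $P$ has rank less than $k$, and so $s\leq K_n/R$. If $|\rho_k|>1/R$, then $P$ has rank at least $k$, and so $s\geq1/(K_nR)$. The choice $e^x=2K_n/s$ excludes the first case and proves the lower bound. The choice $e^x=1/(2eK_ns)$ excludes the second case and proves the upper bound. By \eqref{eq_n}, both values of $x$ lie in $[0,nT]$ for large $k$.
\end{proof}

\begin{theorem}[Weyl law]\label{thm_weyl}
For every regular motion, and hence for almost every motion, there are infinitely many Floquet exponents and
\begin{equation}\label{eq_weyl}
\re\mu_k=\frac1T\int_0^T\lambda_k(t)\,dt+O\big(k^{3/(2N)}(\log k)^{1/2}\big).
\end{equation}
In particular, with $\mathcal V(t)=\int_{\Omega(t)}(\det D(x,t))^{-1/2}dx$,
\begin{equation}\label{eq_weyl2}
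\lim_{k\to\infty}\frac{\re\mu_k}{k^{2/N}}=\frac{4\pi^2}{T}\int_0^T\big(|B_1|\,\mathcal V(t)\big)^{-2/N}dt .
\end{equation}
\end{theorem}
\begin{proof}
Divide $[0,T]$ into equal dyadic intervals $[t_{i-1},t_i]$ of length $\delta\asymp n^{-1/4}(\log n)^{1/2}$. Use Lemma \ref{lem_eig}, then Lemma \ref{lem_mult} fewer than $T/\delta$ times, and finally Lemma \ref{lem_short}. This yields
\[
T\re\mu_k=-\sum_i\log s_k(U(t_i,t_{i-1}))+O(\delta^{-1}\sqrt n\log n)=T\lb_k+O(\delta n+\delta^{-1}\sqrt n\log n).
\]
The error is $O(n^{3/4}(\log n)^{1/2})$, and $n\asymp k^{2/N}$, which proves \eqref{eq_weyl}. The limit \eqref{eq_weyl2} follows from the elliptic Weyl law and dominated convergence.
\end{proof}

\begin{remark}
Theorem \ref{thm_weyl} applies to almost every small perturbation of the shell in Example \ref{ex_shell}. So the growth constant of the exponents can be lowered by a large factor through an arbitrarily small change of the motion near one boundary point.
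\end{remark}

\section{Floquet expansion on a periodic domain}\label{sec_expansion}
\begin{theorem}\label{thm_expansion}
For every regular motion, and hence for almost every motion, the following hold.
\begin{enumerate}
\item There are radii $R_n\in[e^{nT},e^{nT+1}]$ such that the Riesz projections $P_n$ of $M$ for $|\rho|>1/R_n$ satisfy, for large $n$,
\begin{equation}\label{eq_expansion}
\|U(t,0)(1-P_n)\|\leq\exp\big(-cnt+C\sqrt n\log n\big)\qquad(0<t\leq T).
\end{equation}
Thus, for every $f\in L^2(\Omega_0)$, the finite sums $U(t,0)P_nf$ of generalised Floquet solutions converge to the solution $U(t,0)f$. The convergence is uniform, with all derivatives, on $\overline{\Omega_0}\times[t_1,\infty)$ for each $t_1>0$.
\item The initial values of the generalised Floquet solutions span a dense subspace of $L^2(\Omega_0)$.
\item No non-zero solution decays faster than every exponential.
\end{enumerate}
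\end{theorem}
\begin{proof}
Take $x=nT$ in \eqref{eq_proj}, and apply \eqref{eq_convex} to the solution with initial value $(1-P_n)f$. This gives
\[
\|U(t,0)(1-P_n)f\|\leq K_nR_n^{-ct/T}\|f\|,
\]
which is \eqref{eq_expansion}. The stated convergence follows from the contraction property and parabolic smoothing.

In particular $MP_nf\to Mf$, so the closed span of the generalised eigenvectors contains $\Ran M$. This range is dense by Lemma \ref{lem_q}, which proves the second statement.

Finally, suppose that $\|M^mf\|^{1/m}\to0$. Letting $m\to\infty$ in $P_nf=M_{P_n}^{-m}P_nM^mf$ shows that $P_nf=0$ for every large $n$. Then $Mf=0$ by the first statement, and so $f=0$ by Lemma \ref{lem_q}.
\end{proof}

\begin{remark}
Completeness is also generic in the sense of Baire. Riesz projections depend continuously on the motion, so the distance from a fixed $f$ to the span of the generalised eigenvectors is upper semicontinuous on $\mathcal M$. Taking $f$ from a countable dense set shows that the motions with the second property form a $G_\delta$ set, which is dense by Theorem \ref{thm_expansion}. The arguments above do not decide whether completeness holds for every smooth motion.
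\end{remark}

\begin{thebibliography}{99}
\bibitem{All} J. Allwright, Reaction-diffusion problems on time-periodic domains, arXiv:2210.11516 (2022).
\bibitem{BT} C. Bardos and L. Tartar, Sur l'unicit\'e r\'etrograde des \'equations paraboliques et quelques questions voisines, \emph{Arch. Rational Mech. Anal.} 50 (1973).
\bibitem{BMS} W. Bordeaux Montrieux and J. Sj\"ostrand, Almost sure Weyl asymptotics for non-self-adjoint elliptic operators on compact manifolds, \emph{Ann. Fac. Sci. Toulouse Math.} 19 (2010).
\bibitem{CasLaz} A. Castro and A. C. Lazer, Results on periodic solutions of parabolic equations suggested by elliptic theory, \emph{Boll. Un. Mat. Ital. B} (6) 1 (1982).
\bibitem{CLM1} S.-N. Chow, K. Lu and J. Mallet-Paret, Floquet theory for parabolic differential equations, \emph{J. Differential Equations} 109 (1994).
\bibitem{CLM2} S.-N. Chow, K. Lu and J. Mallet-Paret, Floquet bundles for scalar parabolic equations, \emph{Arch. Rational Mech. Anal.} 129 (1995).
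\bibitem{DF} H. Donnelly and C. Fefferman, Nodal sets of eigenfunctions on Riemannian manifolds, \emph{Invent. Math.} 93 (1988).
\bibitem{EFV} L. Escauriaza, F. J. Fern\'andez and S. Vessella, Doubling properties of caloric functions, \emph{Appl. Anal.} 85 (2006); arXiv:math/0611462.
\bibitem{FI} A. V. Fursikov and O. Yu. Imanuvilov, \emph{Controllability of Evolution Equations}, Lecture Notes Series 34, Seoul National University, 1996.
\bibitem{GK} I. C. Gohberg and M. G. Krein, \emph{Introduction to the Theory of Linear Nonselfadjoint Operators}, American Mathematical Society, 1969.
\bibitem{GT} M. Gonz\'alez-Burgos and L. de Teresa, Controllability results for cascade systems of $m$ coupled parabolic PDEs by one control force, \emph{Port. Math.} 67 (2010), 91--113.
\bibitem{HS} M. Hager and J. Sj\"ostrand, Eigenvalue asymptotics for randomly perturbed non-selfadjoint operators, \emph{Math. Ann.} 342 (2008).
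\bibitem{Hess} P. Hess, \emph{Periodic-Parabolic Boundary Value Problems and Positivity}, Longman, 1991.
\bibitem{HSY} B. R. Hunt, T. Sauer and J. A. Yorke, Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces, \emph{Bull. Amer. Math. Soc.} 27 (1992).
\bibitem{Kuc1} P. Kuchment, \emph{Floquet Theory for Partial Differential Equations}, Birkh\"auser, 1993.
\bibitem{Kuc2} P. Kuchment, An overview of periodic elliptic operators, \emph{Bull. Amer. Math. Soc.} 53 (2016); arXiv:1510.00971.
\bibitem{LLPZ} S. Liu, Y. Lou, R. Peng and M. Zhou, Monotonicity of the principal eigenvalue for a linear time-periodic parabolic operator, \emph{Proc. Amer. Math. Soc.} 147 (2019); arXiv:1903.11757.
\end{thebibliography}
\end{document}
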